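\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Leb}{\mathcal L}
\newcommand{\ee}{\mathbf e}
\newcommand{\s}{\mathbf s}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Complex Weierstrass functions]{Peano property and dimension theory
of complex Weierstrass functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $b\ge 2$ be an integer and let $W(t)=\sum_{n\ge0}a_ne^{2\pi\ii b^nt}$,
where $|a_n|$ is comparable to $b^{-\alpha n}$ and $0<\alpha<1$. We attach to
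such series a uniform version of the projection entropy of Feng and Hu, defined
through the growth of their largest fibres, and we compute it. We show that $W$
is a Peano curve if and only if $\alpha<1/2$. In that case its occupation
measure has a H\"older continuous density. If $\alpha\ge1/2$, then the curve has
zero area and $\dim_HW(E)=\alpha^{-1}\dim_HE$ for every set $E\subset\R$. In
particular, for $0<|a|<1$ the series $\sum a^nz^{b^n}$ maps the unit circle onto
a set with interior points exactly when $b|a|^2>1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $b\ge2$ be an integer, let $0<\alpha<1$ and $\Lambda\ge1$, and let
$(a_n)_{n\ge0}$ be complex numbers with
$\Lambda^{-1}b^{-\alpha n}\le|a_n|\le\Lambda b^{-\alpha n}$. The boundary
function
\begin{equation}\label{e-W}
W(t)=\sum_{n=0}^\infty a_ne^{2\pi\ii b^nt}\qquad(t\in\R)
\end{equation}
of the lacunary power series $\sum a_nz^{b^n}$ is called a \emph{complex
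Weierstrass function}. As in Salem and Zygmund \cite{SaZy45}, we call $W$ a
\emph{Peano curve} if its image has interior points. The \emph{occupation
measure} $\nu_f$ of a continuous function $f$ is the image under $f$ of Lebesgue
measure on $[0,1]$.

Our aim is to decide when $W$ is a Peano curve, and to determine how it changes
the Hausdorff dimension of sets. Since $W$ is $\alpha$-H\"older, its image has
zero area when $\alpha>1/2$, and $\dim_HW(E)\le\alpha^{-1}\dim_HE$. The obstacle
to lower bounds is that the arcs of the curve overlap. For iterated function
systems, Feng and Hu \cite{FeHu09} handled arbitrary overlaps by splitting the
entropy of the symbolic space into the part carried by the fibres of the coding
map and the remainder, which they named \emph{projection entropy}. We regard $W$
as a coding map on sequences of $b$-adic digits and count the words in
its largest fibre, which gives an analogous splitting.

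We prove that the resulting projection entropy is as large as it can be
(Theorem~\ref{t-entropy}). We then show that $W$ is a Peano curve when
$\alpha<1/2$, and that it has zero area when $\alpha=1/2$
(Theorem~\ref{t-peano}). For $\alpha\ge1/2$ we show that $W$ multiplies the
dimension of every set by exactly $1/\alpha$, while for $\alpha<1/2$ it has an
open set of values whose level sets have dimension $1-2\alpha$
(Theorem~\ref{t-dim}). These results hold for every integer base and every
choice of the arguments of the $a_n$.

The Peano property of lacunary power series was discovered in 1945 by Salem and
Zygmund \cite{SaZy45}, for large gaps and slowly decaying coefficients. It was
studied further by Kahane, M.~Weiss and G.~Weiss \cite{KWW63}. Belov
\cite{Bel90} obtained it for any given $\alpha<1/2$, provided that the base is
large enough in terms of $\alpha$ (see also the account in \cite{LLZ26}).
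Bara\'nski \cite{Bar02} obtained it for $a_n=b^{-\alpha n}$ and any given $b$,
provided that $\alpha$ is small enough. As far as we know, the threshold had not
been determined for any value of $b$.

More is known about graphs. Building on Ledrappier \cite{Led92} and on
Bara\'nski, B\'ar\'any and Romanowska \cite{BBR14}, Shen \cite{She18} proved
that the graph of the real Weierstrass function with integer base has dimension
$2-\alpha$. This was extended to analytic generating functions by Ren and Shen
\cite{ReSh21}, to $C^r$ ones ($r>1$) by Li, Pan, Tong and Xu \cite{LPTX26}, and
very recently to real bases \cite{Pre26}. Ren and Shen \cite{ReSh24} showed that
for $a_n=b^{-\alpha n}$ the graph of \eqref{e-W} has dimension
$\min\{1/\alpha,3-2\alpha\}$. These theorems concern the graph over an interval.
They do not decide whether the curve has positive area, and they do not control
the image of an arbitrary set.

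Series with random phases were studied by Lai, Lau and Zhang \cite{LLZ26} and by
Luo and Zhang \cite{LuZh26}. For a fixed Borel set $E$ one then has, almost
surely,
\begin{equation}\label{e-LLZ}
\dim_HW(E)=\min\{2,\alpha^{-1}\dim_HE\}.
\end{equation}
The authors of \cite{LLZ26} asked whether the exceptional event can be chosen
independently of $E$, as in Kaufman's theorem on planar Brownian motion
\cite{Kau69}. They also conjectured that their formulas hold for the
deterministic function and all Borel sets \cite[Conjecture 6.1]{LLZ26}. For
integer bases and $0<\alpha<1$, Theorem~\ref{t-dim} shows that \eqref{e-LLZ}
holds for all $E$ if and only if $\alpha\ge1/2$.

Most of our results rest on Proposition~\ref{p-key}. It says that when the
fibres carry positive entropy, the arcs passing near a point cannot concentrate
their positions on a set which is sparse along lines. From \cite{FeHu09} we take
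the viewpoint of fibre entropy and the term projection entropy, but we do not
apply the theorems of that paper. The one deep result we quote is Shmerkin's
inverse theorem \cite{Shm19}, an $L^q$ counterpart of that of Hochman
\cite{Hoc14}. The idea of turning a large fibre of one projection into a set of
translations by means of a nearby projection is due to Wu \cite{Wu25}, and was
used for nonlinear systems in \cite{LPTX26}. The principle that full dimension
and Fourier decay together give a density comes from Shmerkin and Solomyak
\cite{ShSo16}; see \cite{ARW26} for recent results on absolute continuity in
nonlinear settings.

Section~\ref{S2} contains the definitions and the statements. Section~\ref{S3}
compares different arcs of the curve, and Section~\ref{S4} treats fibre entropy.
The key proposition is proved in Section~\ref{S5}. It is applied to projection
entropy and dimension in Section~\ref{S6}, and to the case $\alpha<1/2$ in
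Section~\ref{S7}. Section~\ref{S8} settles the critical exponent, and
Section~\ref{S9} records what remains open.

\section{Statement of main results}\label{S2}

Put $\lambda=b^{-\alpha}$, $\chi=\log(1/\lambda)$ and $\ee(t)=e^{2\pi\ii t}$.
Note that $\lambda b>1$. We identify $\C$ with $\R^2$, and $\R$ with the real
axis. Let $\F$ be the family of functions
\begin{equation}\label{e-F}
f(t)=f(0)+\sum_{j\in\Z}\lambda^jz_j\big(\ee(b^jt)-1\big),
\end{equation}
where $f(0)\in\C$ is arbitrary, $|z_j|\le\Lambda$ for all $j$, and
$|z_j|\ge\Lambda^{-1}$ for $j\ge0$. This family contains $W$, and it is invariant
under translations and rotations of $\C$. Its members with $f(0)=0$ form a
compact subset of $C[0,1]$. Splitting the sum where $b^j|t-t'|=1$ gives a
constant $H\ge1$ with
\begin{equation}\label{e-hol}
|f(t)-f(t')|\le H|t-t'|^\alpha\qquad(f\in\F,\ t,t'\in\R).
\end{equation}
Let $\pi_1z=\operatorname{Re}z$ and $\pi_2z=z$, and set
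$\F_d=\{\pi_df:f\in\F\}$ for $d=1,2$.

Let $\Sigma_n=\{0,\dots,b-1\}^n$. For $u\in\Sigma_n$ and $f\in\F_d$ write
\[
x_u=\sum_{i=1}^nu_ib^{-i},\qquad I_u=[x_u,x_u+b^{-n}],\qquad
f_u(t)=\lambda^{-n}f(x_u+b^{-n}t).
\]
Then $f_u\in\F_d$ (see \eqref{e-piece}) and $(f_u)_v=f_{uv}$. We call $f_u$ a
\emph{piece} of $f$, and $f_u(0)$ its \emph{position}.

\begin{de}\label{d-main}
Let $\rho=(H+1)/(1-\lambda)$. For $f\in\F_d$ set
\[
Z_n(f)=\{u\in\Sigma_n:|f_u(0)|\le\rho\},\qquad
N_n^{(d)}=\max_{f\in\F_d}\#Z_n(f).
\]
The \emph{fibre entropy} and the \emph{uniform projection entropy} of $\F_d$ are
\[
\gamma_d=\lim_{n\to\infty}\frac1n\log N_n^{(d)}\qquad\text{and}\qquad
h_d=\log b-\gamma_d .
\]
\end{de}

The set $Z_n(f)$ is the fibre $f^{-1}(0)$ seen at level $n$, and the other fibres
are reached by adding constants to $f$. The limit exists by Lemma~\ref{l-basic}.
In \cite[Theorem 2.2]{FeHu09}, entropy minus projection entropy is the growth
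rate of the information in the first $n$ symbols, given the projected point.
Definition~\ref{d-main} replaces this information by the logarithm of the
largest number of possible words. We begin by evaluating $h_d$.

\begin{thm}\label{t-entropy}
For $d=1,2$ we have $h_d=\min\{\log b,\,d\chi\}$.
\end{thm}

In the grid of mesh $\lambda^n$, each cube has $\nu_f$-measure
$O(b^{-n}N_n^{(d)})$, and only $O(\min\{b^n,\lambda^{-dn}\})$ cubes meet
$f([0,1])$. So the theorem implies that the entropy of $\nu_f$ with respect to
this grid is $nh_d+o(n)$ for every $f\in\F_d$. This agrees with the geometric
description of projection entropy in \cite[Theorem 2.3]{FeHu09}.

Our main result concerns the image of $W$.

\begin{thm}\label{t-peano}
Let $W$ be as in \eqref{e-W}.
\begin{itemize}
\item[(i)] If $\alpha<1/2$, then $\nu_W$ has a H\"older continuous density $p_W$
on $\C$. For every compact interval $I$ of positive length, $W(I)$ is the
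closure of its interior.
\item[(ii)] If $\alpha\ge1/2$, then $W(\R)$ has zero area.
\end{itemize}
\end{thm}

If $|a|\le1/b$, then $\sum a^n\ee(b^nt)$ is H\"older of every order less than
one, so its image has zero area. Hence we have

\begin{cor}
Let $b\ge2$ be an integer and $0<|a|<1$. The image of the unit circle under
$\sum_{n\ge0}a^nz^{b^n}$ has interior points if $b|a|^2>1$, and has zero area
otherwise.
\end{cor}

The last theorem describes the action of $W$ on arbitrary sets.

\begin{thm}\label{t-dim}
Let $W$ be as in \eqref{e-W}.
\begin{itemize}
\item[(i)] If $\alpha\ge1/2$, then for every $E\subset\R$,
\[
\dim_HW(E)=\dim_H\{(t,W(t)):t\in E\}=\alpha^{-1}\dim_HE .
\]
\item[(ii)] If $\alpha<1/2$, then the $(1-2\alpha)$-dimensional Hausdorff
measure of $W^{-1}(y)\cap[0,1]$ is finite for every $y\in\C$. It is positive for
every $y$ in $\{p_W>0\}$, which is open in $\C$ and dense in $W(\R)$.
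\end{itemize}
\end{thm}

For example, $\sum 2^{-n/2}\ee(2^nt)$ shares two classical properties of planar
Brownian motion: it doubles the dimension of every set, and its range has zero
area. The level sets in (ii) are counterexamples to \eqref{e-LLZ}.

\section{Some geometric properties of the pieces}\label{S3}

From now on $\|\cdot\|$ is the supremum norm on $[0,1]$. The letters $C,c$ denote
positive constants which may change from line to line. They never depend on
$f$, on words, or on the scale.

For $f$ as in \eqref{e-F} and $u\in\Sigma_n$, let $\bar u$ be the integer
$b^nx_u$. Then
\begin{equation}\label{e-piece}
f_u(t)=f_u(0)+\sum_{j\in\Z}\lambda^jz_{j+n}\,\ee(b^j\bar u)\big(\ee(b^jt)-1\big).
\end{equation}
The terms with $j\ge0$ do not depend on $u$, so two pieces of the same level
differ by a smooth function. We need to know that this function is not too flat.
Separation estimates of this kind appear in \cite{ReSh21}.

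\begin{lem}\label{l-sep}
There is an integer $\omega\ge2$ with the following property. Let $f\in\F_d$, let
$u,u'\in\Sigma_n$ be distinct words whose longest common suffix has length $k$,
and let $\Delta=f_u-f_{u'}$. Then
\begin{itemize}
\item[(i)] $c\,b^{-\omega k}\le\|\Delta'\|\le C(\lambda b)^{-k}$;
\item[(ii)] $\|\Delta''\|\le C\|\Delta'\|$ and $\|\Delta'\|\le C\|\Delta\|$;
\item[(iii)] $|\Delta(t)-\Delta(0)|\le CT^{\omega+1}\|\Delta'\|$ whenever
$T\ge1$ and $|t|\le T$;
\item[(iv)] for $0<\ep\le1$, the set
$\{t\in[0,1]:|\Delta'(t)|\le\ep\|\Delta'\|\}$ is covered by $C$ intervals of
length $C\ep^{1/\omega}$.
\end{itemize}
\end{lem}

\begin{proof}
The integer $\bar u-\bar u'$ is divisible by $b^k$ but not by $b^{k+1}$, and
$k<n$. So by \eqref{e-piece},
$\Delta(t)=\Delta(0)+\lambda^{-k}\pi_dg(b^{-k}t)$, where
\[
g(t)=\sum_{j\ge1}\lambda^{-j}\zeta_j\big(\ee(b^{-j}t)-1\big),\qquad
|\zeta_j|\le2\Lambda,\qquad|\zeta_1|\ge c_0:=\frac{|\ee(1/b)-1|}{\Lambda}.
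\]
For $l\ge1$ we have
\[
g^{(l)}(t)=\lambda^{-1}(2\pi\ii/b)^l\big(\zeta_1\ee(t/b)+E_l(t)\big),\qquad
|E_l(t)|\le\frac{2\Lambda}{\lambda b^l-1}.
\]
Thus each $g^{(l)}$ is bounded on $\R$, which gives the upper bound in (i).
Choose $\omega\ge2$ so that the last fraction is at most $c_0/4$ for
$l\ge\omega-1$. Since
$\max\{|\operatorname{Re}w|,|\operatorname{Re}\ii w|\}\ge|w|/\sqrt2$, at every
$t$ one of $|\operatorname{Re}g^{(\omega-1)}(t)|$ and
$|\operatorname{Re}g^{(\omega)}(t)|$ is at least $c$. Hence
$m(t):=\max_{1\le l\le\omega}|\Delta^{(l)}(t)|$ satisfies
\[
m(t)\ge c\lambda^{-k}b^{-\omega k}\qquad\text{and}\qquad
\sup_\R|\Delta^{(\omega+1)}|\le Cm(t)\qquad(t\in\R).
\]
Write $m=m(0)$. By Taylor's formula, $cm\le m(t)\le Cm$ on $[0,1]$, and (iii)
holds with $m$ in place of $\|\Delta'\|$.

It follows that $[0,1]$ splits into $C$ intervals, on each of which some real
coordinate of some $\Delta^{(l)}$, $1\le l\le\omega$, has modulus at least $cm$.
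Now if a real function satisfies $|\varphi^{(j)}|\ge1$ on an interval, with
$j\ge1$, then $\{|\varphi|\le\ep\}$ has $O_j(1)$ components by Rolle's theorem.
Each has length $O_j(\ep^{1/j})$, as one sees from a $j$-th difference. So (iv)
holds with $m$ in place of $\|\Delta'\|$. Taking $\ep$ small shows that
$\|\Delta'\|\ge cm$. This proves everything except the second inequality in
(ii). That one follows from the first, by integrating $\Delta'$ over a short
interval containing a point where $|\Delta'|$ is largest.
\end{proof}

Write $\widehat{\nu_f}(\xi)=\int_0^1\ee(\xi\cdot f(t))\,dt$ for $\xi\in\R^2$.

\begin{cor}\label{c-fourier}
We have $|\widehat{\nu_f}(\xi)|\le C|\xi|^{-c}$ for all $f\in\F$ and
$|\xi|\ge1$.
\end{cor}

\begin{proof}
Let $\Delta$ be as in Lemma~\ref{l-sep} with $d=1$, and suppose that
$\tau=|\xi|\,\|\Delta'\|\ge1$. Remove the intervals in (iv) with
$\ep=\tau^{-1/3}$, and integrate by parts on the remaining ones, using (ii). This
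gives
\[
\Big|\int_0^1\ee(|\xi|\Delta(t))\,dt\Big|\le C\ep^{1/\omega}+C\tau^{-1}\ep^{-2}
\le C\tau^{-1/(3\omega)}.
\]
The same bound holds with any positive number in place of $|\xi|$, and it is
trivial when $\tau<1$. Now $\xi\cdot f=|\xi|g$ with $g\in\F_1$. By the
Cauchy--Schwarz inequality and (i),
\[
|\widehat{\nu_f}(\xi)|^2
\le\int_0^1\Big|b^{-n}\sum_{u\in\Sigma_n}\ee\big(|\xi|\lambda^ng_u(t)\big)\Big|^2dt
\le b^{-n}+C\big(|\xi|b^{-(\omega+1)n}\big)^{-1/(3\omega)}.
\]
Choose $n$ with $b^{(\omega+1)n}$ comparable to $|\xi|^{1/2}$.
\end{proof}

\section{Fibre entropy associated with lacunary series}\label{S4}

In this section and the next we fix $d\in\{1,2\}$, and write $N_n=N_n^{(d)}$ and
$\gamma=\gamma_d$.

\subsection{Elementary properties}
The telescoping arguments of \cite{FeHu09} rest on the fact that, once the first
symbol is known, the projections of a sequence and of its shift determine each
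other. Part (i) below is the corresponding fact here.

\begin{lem}\label{l-basic}
Let $f\in\F_d$.
\begin{itemize}
\item[(i)] $Z_{n+m}(f)=\{uv:u\in Z_n(f),\ v\in Z_m(f_u)\}$.
\item[(ii)] The limit $\gamma$ exists, and
$e^{\gamma n}\le N_n\le e^{\gamma n+o(n)}$.
\item[(iii)] A ball of radius $t\ge1$ contains $f_u(0)$ for at most $Ct^dN_n$
words $u\in\Sigma_n$. A ball of radius $\lambda^n$ meets $f(I_u)$ for at most
$N_n$ words $u\in\Sigma_n$.
\item[(iv)] $\gamma\ge\max\{0,\log b-d\chi\}$.
\end{itemize}
\end{lem}

\begin{proof}
If $m\ge1$ and $uv\in Z_{n+m}(f)$, then
$|f_u(0)|\le H+\lambda^m|f_{uv}(0)|\le\rho$. This gives (i). Hence
$N_{n+m}\le N_nN_m$, and since $N_n\ge1$ we obtain (ii) and $\gamma\ge0$. As
$\F_d$ is invariant under adding constants, any ball of radius $\rho$ contains
$f_u(0)$ for at most $N_n$ words. This and $\rho\ge H+1$ give (iii). All the
$b^n$ positions lie in a ball of radius $H\lambda^{-n}$, so (iv) follows from
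(iii).
\end{proof}

The next lemma resembles the relativized Shannon--McMillan--Breiman
theorem of \cite{FeHu09}. It shows that a fibre of nearly maximal size, after
pruning, grows at the rate $\gamma$ along every branch. A \emph{prefix of} a set
of words means a prefix of one of its members.

\begin{lem}\label{l-prune}
Every nonempty $U\subset Z_n(f)$ has a subset $U'$ with $\#U'\ge\#U/2$ such that,
for $0\le j\le j'\le n$, each prefix of $U'$ of length $j$ extends to at least
\[
\frac{\#U}{2(n+1)N_jN_{n-j'}}
\]
prefixes of $U'$ of length $j'$.
\end{lem}

\begin{proof}
As long as the current set has a prefix, of some length $j$, with fewer than
$\#U/(2(n+1)N_j)$ extensions in that set, delete these extensions. There are at
most $N_j$ prefixes of length $j$, and each is treated at most once. So at most
half of $U$ is deleted. Finally, a word of length $j'$ has at most $N_{n-j'}$
extensions in $Z_n(f)$.
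\end{proof}

\subsection{Sets almost invariant under many translations}
We use the following part of \cite[Theorem 2.1]{Shm19}, with $q=2$. Here
$\|\mu\|_2^2=\sum_x\mu(\{x\})^2$.

\begin{thm}[Shmerkin]\label{t-inv}
Given $\ep>0$ and $D_0$, there are an integer $D\ge D_0$ and $\delta_0>0$ such
that the following holds for all large $l$, with $m=lD$. Let $\mu,\nu$ be
probability measures on $2^{-m}\Z\cap[0,1)$ with
$\|\mu*\nu\|_2\ge2^{-\delta_0m}\|\mu\|_2$. After translating $\mu$ and $\nu$ by
elements of $2^{-m}\Z$, there are nonempty sets $A\subset\operatorname{supp}\mu$,
$B\subset\operatorname{supp}\nu$ and integers $R'_i,R''_i$ $(0\le i<l)$ such that
\begin{itemize}
\item[(i)] $\nu(B)\ge2^{-\ep m}$;
\item[(ii)] each dyadic interval of length $2^{-iD}$ meeting $A$ (resp., $B$)
contains exactly $R'_i$ (resp., $R''_i$) dyadic intervals of length
$2^{-(i+1)D}$ meeting $A$ (resp., $B$);
\item[(iii)] for each $i$, either $R''_i=1$ or $R'_i\ge2^{(1-\ep)D}$.
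\end{itemize}
\end{thm}

\begin{lem}\label{l-add}
Let $\kappa,\eta>0$ and positive constants $(C_\ep)_{\ep>0}$ be given. There is
$\delta_1>0$ such that the following holds for all large integers $Q$. Let
$T\subset\Z\cap[0,Q]$ satisfy $\#T\ge Q^{\kappa-\delta_1}$. Assume that for all
$\ep>0$ and $s\ge s'\ge1$, the part of $T$ in any interval of length $s$ is
covered by $C_\ep(s/s')^{\kappa+\ep}$ intervals of length $s'$. If $X\subset\Z$
is finite and nonempty, and
\[
\sum_{\tau\in T}\#\big(X\cap(X-\tau)\big)\ge Q^{-\delta_1}\,\#T\,\#X,
\]
then some interval of length $2Q$ contains at least $Q^{1-\eta}$ points of $X$.
\end{lem}

\begin{proof}
Every pair $x,x+\tau$ counted in the sum lies in one of the sets
$X\cap[iQ,(i+2)Q)$, and the sizes of these sets add up to $2\#X$. So, losing a
factor $2$ in the hypothesis, we may assume that $X\subset[0,2Q)$.

Fix $0<\ep<\kappa/3$ with $(1-\ep)(\kappa-3\ep)/(\kappa+2\ep)\ge1-\eta$, and
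$D_0$ with $2^{\ep D_0}\ge6C_\ep$. Take $D,\delta_0$ from Theorem~\ref{t-inv} and
put $\delta_1=\min\{\ep,\delta_0/2\}$. Let $m=lD$ be the least multiple of $D$
with $2^m\ge8Q$, and let $\mu,\nu$ be uniform on $2^{-m}X$ and $2^{-m}T$. The sum
in the hypothesis equals $\langle1_X*1_T,1_X\rangle$. Hence, by the
Cauchy--Schwarz inequality,
\[
\|\mu*\nu\|_2\ge\tfrac12Q^{-\delta_1}\|\mu\|_2\ge2^{-\delta_0m}\|\mu\|_2 .
\]
In the conclusion of the theorem we have
$\prod_iR''_i=\#B\ge2^{(\kappa-3\ep)m}$ for large $Q$, whereas the covering
assumption gives $R''_i\le2^{(\kappa+2\ep)D}$. So $R''_i>1$ for at least
$l(\kappa-3\ep)/(\kappa+2\ep)$ indices. By (iii),
$\#X\ge\prod_iR'_i\ge Q^{1-\eta}$.
\end{proof}

\section{Estimates for the positions of the pieces in a fibre}\label{S5}

Throughout this section we assume that $\gamma>0$. From here on $L$ is a large
integer and
\[
r=\lambda^L .
\]
The terms $o(L)$ and $r^{o(1)}$ refer to $L\to\infty$ with the other parameters
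fixed, and they are uniform in functions and words.

Fix a positive integer $k_*$ with $(\lambda b)^{-k_*}\le\lambda^{11}$. Let $\s(u)$
be the suffix of length $k_*L$ of a word $u$. Given $f\in\F_d$, $n\ge k_*L$ and
$\s\in\Sigma_{k_*L}$, choose a word $u\in\Sigma_n$ ending in $\s$ and put
$g_\s=f_u-f_u(0)$. By Lemma~\ref{l-sep}(i), for large $L$,
\begin{equation}\label{e-shape}
\|f_u-f_u(0)-g_{\s(u)}\|\le r^{10}\qquad\text{for all }u\in\Sigma_n .
\end{equation}
So a piece is essentially determined by its suffix and its position.

A \emph{cell} is a set $\{\s\}\times P$, where $\s\in\Sigma_{k_*L}$ and $P$ is a
cube of the grid of mesh $r^2$ in $\R^d$. For a family $A$ of cells and
$n\ge k_*L$, put
\[
M_n(A)=\max_{f\in\F_d}\#\big\{u\in Z_n(f):(\s(u),f_u(0))\in\textstyle\bigcup A\big\}.
\]
By Lemma~\ref{l-basic}(i),
\begin{equation}\label{e-sub}
M_{m+n}(A)\le N_mM_n(A).
\end{equation}
We call $A$ \emph{$\eta$-thin} if, for every $\s$ and every segment
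$J\subset\R^d$ of length $r$, at most $r^{\eta-1}$ cells $\{\s\}\times P\in A$
satisfy $\operatorname{dist}(P,J)\le r^2$.

\begin{pro}\label{p-key}
For every $\eta>0$ there are an integer $R\ge k_*$ and $\ep>0$ such that, for all
large $L$, every $\eta$-thin family $A$ satisfies
$M_{RL}(A)\le e^{\gamma RL}r^\ep$.
\end{pro}

\begin{proof}
Suppose that this fails for some $\eta$. For each $i\ge k_*$ it then fails with
$R=i$ and $\ep=1/i$ for arbitrarily large $L$. Choose such values $L=L_i$,
increasing, and so large that $N_m\le e^{\gamma m+L_i/i}$ for all $m\le iL_i$. Let
$A_L$ be the corresponding $\eta$-thin families. By \eqref{e-sub}, along this
sequence,
\begin{equation}\label{e-rich}
M_{RL}(A_L)\ge e^{\gamma RL-o(L)}\qquad\text{for each fixed }R\ge k_* .
\end{equation}
Put $\kappa=\gamma/\log b$. Let $\delta_1$ be given by Lemma~\ref{l-add} for
$\kappa$, $\eta/2$ and the constants $C_\ep$ of Step 3 below, which depend only
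on $b$ and the sequence $(N_n)$. Fix $0<\delta<\min\{1,\chi\delta_1/4\}$. We
reach a contradiction in four steps.

\medskip\noindent{\em Step 1. A family of almost minimal size.}

Call a sequence of subfamilies $B_L\subset A_L$, defined along some subsequence,
\emph{$R$-rich} if $M_{RL}(B_L)\ge e^{\gamma RL-o(L)}$. Let $\beta(R)$ be the
infimum of $\liminf L^{-1}\log\#B_L$ over all $R$-rich sequences. By
\eqref{e-sub}, an $R'$-rich sequence is $R$-rich when $R'\ge R$, so $\beta$ is
nondecreasing. Only $e^{CL}$ cells meet $\Sigma_{k_*L}\times B(0,\rho)$, so
$\beta$ is bounded, by \eqref{e-rich}.

Fix $R$ with $\beta(R)>\sup\beta-\delta$, and put $R_1=R+2$. Let $R'$ be a large
integer, to be specified in Step 2 in terms of $R_1$. Since
$\beta(R')<\beta(R)+\delta$, there is an $R'$-rich sequence $B=B_L$ with
$\#B\le e^{(\beta(R)+\delta)L}$. We keep to its subsequence from now on. Every
$R$-rich sequence $B'$ then satisfies
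\begin{equation}\label{e-min}
\#B'\ge e^{-2\delta L}\,\#B\qquad\text{for large }L .
\end{equation}

Let $n=R'L$. Choose $f\in\F_d$ and $U\subset Z_n(f)$ such that
$\#U\ge e^{\gamma n-o(L)}$ and $(\s(u),f_u(0))\in\bigcup B$ for all $u\in U$. Let
$U_j$ be the set of prefixes of $U$ of length $j$. By Lemma~\ref{l-prune} we may
assume that $\#U_j\ge e^{\gamma j-o(L)}$, and that each word in $U_j$ has at
least $e^{\gamma(n-j)-o(L)}$ extensions in $U$.

\medskip\noindent{\em Step 2. Two close pieces with many common extensions.}

Call $\Gamma\subset U_j$ a \emph{cluster} if $\|f_p-f_{p'}\|\le\lambda^{n-j}$ for
all $p,p'\in\Gamma$. Call $p,p'\in U_j$ \emph{transversal} if
$\|(f_p-f_{p'})'\|\ge\lambda^{n-j}e^{-\delta L}$. Let $\ell$ be the largest
integer with $b^{(\omega+1)\ell}\le e^{\delta L/2}$, and let $j_0=n-R_1L$. We
claim that for large $L$ there is $j\le j_0$ such that some cluster in $U_j$
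contains at least $e^{\gamma\ell/4}$ pairwise transversal words.

Suppose not, and let $K_j$ be the largest size of a cluster in $U_j$. Let
$\ell\le j\le j_0$ and let $\Gamma\subset U_j$ be a cluster. Take a maximal
pairwise transversal subset of $\Gamma$, and group the words of $\Gamma$ around
its members. Then subdivide according to position. This splits $\Gamma$ into at
most $Ce^{\gamma\ell/4}$ sets $\Gamma'$, in each of which all differences
$\Delta=f_p-f_{p'}$ satisfy
\[
\|\Delta'\|\le2\lambda^{n-j}e^{-\delta L},\qquad|\Delta(0)|\le\lambda^{n-j}/2 .
\]
By Lemma~\ref{l-sep}(i), for large $L$ all words of $\Gamma'$ end in the same
$w\in\Sigma_\ell$. If $p=qw$ and $p'=q'w$, then
$(f_q-f_{q'})(x)=\lambda^\ell\Delta(b^\ell(x-x_w))$. So Lemma~\ref{l-sep}(iii)
gives
\[
\|f_q-f_{q'}\|\le\lambda^{\ell}\lambda^{n-j}
\big(\tfrac12+Cb^{(\omega+1)\ell}e^{-\delta L}\big)\le\lambda^{n-(j-\ell)} .
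\]
Thus $\{q:qw\in\Gamma'\}$ is a cluster in $U_{j-\ell}$, and
$K_j\le Ce^{\gamma\ell/4}K_{j-\ell}$. We iterate this a bounded number of times,
and use $K_j\le b^\ell$ for $j<\ell$. The result is
$K_{j_0}\le e^{\gamma j_0/4+L}$ for large $L$.

On the other hand, suppose that $R'\ge(k_*+1)R_1$. Group the words of $U_{j_0}$
by their last $k_*R_1L$ letters, and by their positions up to an error
$\lambda^{R_1L}/2$. By Lemma~\ref{l-sep}(i) the groups are clusters. There are at
most $e^{C_1R_1L}$ of them, where $C_1$ does not depend on $R'$. Hence
\[
\gamma j_0-o(L)\le C_1R_1L+\gamma j_0/4+L .
\]
We choose $R'$ so that also $\frac34\gamma(R'-R_1)>C_1R_1+1$. Then the last
display is false for large $L$, and the claim follows.

Take $j$ and the transversal words given by the claim, and put $m=n-j$, so that
$R_1L\le m\le R'L$. For each of these words $p$, the set
$E_p=\{w\in\Sigma_m:pw\in U\}$ has at least $e^{\gamma m-o(L)}$ elements. If $p_0$
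is a fixed word of the cluster, then all the $E_p$ lie in
$\{w:|f_{p_0w}(0)|\le\rho+1\}$, which has at most $CN_m$ elements. So they have
density at least $\sigma=e^{-o(L)}$ in a common set. Among $2/\sigma$ or more
sets of density at least $\sigma$, two have an intersection of density at least
$\sigma^2/2$, by the Cauchy--Schwarz inequality. Since $\ell$ is comparable to
$L$, we obtain transversal $p,p'$ such that $E=E_p\cap E_{p'}$ has at least
$e^{\gamma m-o(L)}$ elements.

Put $g=f_p$ and $\Phi=\lambda^{-m}(f_{p'}-f_p)$. Then $E\subset Z_m(g)$,
$\|\Phi\|\le1$ and $\|\Phi'\|\ge e^{-\delta L}$. By Lemma~\ref{l-sep}(ii),
$\|\Phi'\|$ and $\|\Phi''\|$ are at most $C$. Moreover,
\begin{equation}\label{e-two}
(\s(w),g_w(0))\ \text{ and }\ (\s(w),g_w(0)+\Phi(x_w))\ \text{ lie in }
\textstyle\bigcup B\qquad(w\in E).
\end{equation}

\medskip\noindent{\em Step 3. A set of translations along a line.}

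By Lemma~\ref{l-sep}(iv), the words $w\in E$ with $|\Phi'(x_w)|\le e^{-2\delta L}$
have at most $C$ different prefixes of length $\ell$. So there are at most
$CN_{m-\ell}\le\#E/2$ of them. We remove them, and then prune $E$ by
Lemma~\ref{l-prune}.

Let $k=\lceil\alpha L\rceil$, so that $r/b<b^{-k}\le r$ and $k\le L$. Fix
$w_0\in E$, write $x_0=x_{w_0}$, and let $v_0$ be the prefix of $w_0$ of length
$k$. Let $V$ be the set of prefixes of $E$ of length $2k$ which extend $v_0$.
Then $\#V\ge e^{\gamma k-o(L)}=r^{-\kappa+o(1)}$. Put
\[
\theta=\frac{\Phi'(x_0)}{|\Phi'(x_0)|},\qquad
\tau(v)=\Big\lfloor\frac{|\Phi'(x_0)|\,(x_v-x_{v_0})}{r^2}\Big\rfloor,\qquad
T=\tau(V).
\]
Then $T\subset\Z\cap[0,Q]$ for an integer $Q$ comparable to $1/r$. By Taylor's
formula at $x_0$, there is $a\in\R^d$ such that
\begin{equation}\label{e-lin}
|\Phi(x)-a-\tau(v)r^2\theta|\le Cr^2\qquad(v\in V,\ x\in I_v).
\end{equation}

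The points $x_v$ are $b^{-2k}$-separated and $|\Phi'(x_0)|\ge e^{-2\delta L}$. So
$\tau$ takes each value at most $Ce^{2\delta L}$ times, and
$\#T\ge Q^{\kappa-\delta_1}$ for large $L$. By Lemma~\ref{l-basic}(i), a prefix of
$V$ has at most $N_i=b^{\kappa i+o(i)}$ extensions by $i$ letters to prefixes of
$V$. Hence for all $s\ge s'>0$, the part of $\{x_v:v\in V\}$ in an interval of
length $s$ is covered by $O_\ep((s/s')^{\kappa+\ep})$ intervals of length $s'$.
This property is invariant under affine maps. For $s'\ge1$, taking integer parts
costs only a factor $2$. So $T$ satisfies the covering assumption of
Lemma~\ref{l-add}, with constants $C_\ep$ depending only on $b$ and $(N_n)$.

\medskip\noindent{\em Step 4. Almost invariance of $B$.}

For $v\in V$, let $B_v\subset B$ consist of the cells which contain
$(\s(w),g_w(0))$ for some $w\in E$ extending $v$. There are at least
$e^{\gamma(m-2k)-o(L)}$ such $w$, and $m-2k\ge RL$. Using the function $g_v$ and
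then \eqref{e-sub}, we get
\[
M_{m-2k}(B_v)\ge e^{\gamma(m-2k)-o(L)},\qquad M_{RL}(B_v)\ge e^{\gamma RL-o(L)},
\]
uniformly in $v$. We apply \eqref{e-min} to the smallest of the $B_v$, and find
that $\#B_v\ge e^{-2\delta L}\#B$ for all $v\in V$.

Give $\Sigma_{k_*L}\times\R^d$ the product $|\cdot|$ of counting measure and
Lebesgue measure. Translations and neighbourhoods refer to the second
coordinate. Let $Y$ be the union of $a+\bigcup B$ and the $C_2r^2$-neighbourhood
of $\bigcup B$, where $C_2$ is a large constant. Then $|Y|\le Cr^{2d}\#B$. By
\eqref{e-two} and \eqref{e-lin}, both $a+\bigcup B_v$ and its translate by
$\tau(v)r^2\theta$ lie in $Y$. Therefore
\[
|Y\cap(Y-\tau r^2\theta)|\ge r^{2d}e^{-2\delta L}\#B\ge Q^{-\delta_1}|Y|
\qquad(\tau\in T).
\]
Sum over $\tau$ and apply Fubini's theorem along the progressions
$z+r^2\Z\theta$. We find $(\s,z)$ such that
$X=\{i\in\Z:(\s,z+ir^2\theta)\in Y\}$ is finite, nonempty, and satisfies the
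hypothesis of Lemma~\ref{l-add}.

So a segment of length $Cr$ contains $Q^{1-\eta/2}$ points of $Y$ which are
$r^2$-separated and have first coordinate $\s$. At least half of them lie in one
of the two parts of $Y$. In either case, at least $cr^{\eta/2-1}$ cells of $B$
with first coordinate $\s$ lie within $Cr^2$ of a segment of length $Cr$. That
region is covered by the $r^2$-neighbourhoods of $C$ segments of length $r$.
Since $B\subset A_L$ is $\eta$-thin, $cr^{\eta/2-1}\le Cr^{\eta-1}$, which is
false for large $L$.
\end{proof}

We shall use the proposition in the following form.

\begin{cor}\label{c-key}
For every $c_1>0$ there are an integer $R\ge k_*$ and $\ep>0$ such that the
following holds for all large $L$. For $\s\in\Sigma_{k_*L}$, let
$G_\s:\R^d\to[0,\infty)$ satisfy
\begin{itemize}
\item[(a)] $G_\s\le r^{-\ep}$, and $G_\s$ has Lipschitz constant at most
$r^{-2-\ep}$;
\item[(b)] $\int_JG_\s\le r^{1+c_1}$ for every segment $J$ of length $r$, the
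integral being taken with respect to length.
\end{itemize}
Then for all $f\in\F_d$ and $RL\le n\le2RL$,
\[
\sum_{u\in Z_n(f)}G_{\s(u)}(f_u(0))\le e^{\gamma n}r^\ep .
\]
\end{cor}

\begin{proof}
Put $\eta=c_1/8$, take $R$ and $\ep_0$ from Proposition~\ref{p-key}, and let
$\ep=\min\{\eta,\ep_0\}/3$. Let $A$ consist of the cells $\{\s\}\times P$ such
that $G_\s>r^\eta$ at some point of $P$. By (a), $G_\s\ge r^\eta/2$ on the ball of
radius $r^{2+2\eta}/2$ about that point. So the integral of $G_\s$ over this ball
is at least $cr^{2d+5\eta}$. For fixed $\s$ these balls have bounded overlap. By
(b), the integral of $G_\s$ over the $4r^2$-neighbourhood of a segment $J$ of
length $r$ is at most $Cr^{2d-1+c_1}$. Hence at most $Cr^{3\eta-1}$ of the cubes
$P$ are within $r^2$ of $J$, and $A$ is $\eta$-thin. By \eqref{e-sub}, the sum is
at most
\[
N_nr^\eta+N_{n-RL}M_{RL}(A)\,r^{-\ep}
\le e^{\gamma n+o(L)}\big(r^\eta+r^{\ep_0-\ep}\big)\le e^{\gamma n}r^\ep .
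\qedhere
\]
\end{proof}

Note that $R$ and $\ep$ are fixed before $L$ tends to infinity. So for (a) it is
enough to have the bounds $r^{-o(1)}$ and $r^{-2-o(1)}$.

\section{Proofs of Theorem \ref{t-entropy} and Theorem \ref{t-dim}(i)}\label{S6}

\subsection{Proof of Theorem \ref{t-entropy}}
Put $N_n^{(0)}=b^n$ and $\gamma_0=\log b$. We claim that for $d=1,2$,
\begin{equation}\label{e-ind}
\gamma_d>0\quad\Longrightarrow\quad\gamma_d\le\gamma_{d-1}-\chi .
\end{equation}
Together with Lemma~\ref{l-basic}(iv), this gives $\gamma_1=\log b-\chi$ and then
$\gamma_2=\max\{0,\log b-2\chi\}$, which is the theorem.

Suppose that $\gamma=\gamma_d>\max\{0,\gamma_{d-1}-\chi\}$. Let
$\vartheta:\R^d\to[0,1]$ be a Lipschitz function equal to $1$ on $B(0,\rho+1)$
and supported in $B(0,\rho+2)$. For $f\in\F_d$ and $n\ge k_*L$, with $g_\s$ as in
\eqref{e-shape}, define
\[
G_\s(z)=e^{-2\gamma L}\sum_{w\in\Sigma_{2L}}
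\vartheta\Big(\frac{z+g_\s(x_w)}{r^2}\Big).
\]
Near any point at most $CN_{2L}^{(d)}$ terms are nonzero, by
Lemma~\ref{l-basic}(iii). So condition (a) of Corollary~\ref{c-key} holds.

Let $J$ be a segment of length $r$. Each word $w=w_1w_2$, with
$w_1,w_2\in\Sigma_L$, contributes at most $Ce^{-2\gamma L}r^2$ to $\int_JG_\s$. It
contributes only if $-g_\s(x_w)$ is within $Cr^2$ of $J$. In that case
$(g_\s)_{w_1}(0)$ lies in a fixed ball of radius $C$, which leaves $CN_L^{(d)}$
choices for $w_1$. Given $w_1$, there are at most $CN_L^{(d-1)}$ choices for
$w_2$. This is trivial for $d=1$. For $d=2$ it is Lemma~\ref{l-basic}(iii),
applied to the component of $(g_\s)_{w_1}$ orthogonal to $J$, which belongs to
$\F_1$. Thus
\[
\int_JG_\s\le r\,e^{(\gamma_{d-1}-\gamma-\chi)L+o(L)}\le r^{1+c_1}
\]
for a constant $c_1>0$, and (b) holds.

Take $R,\ep$ from Corollary~\ref{c-key}, and let $n=RL$. By \eqref{e-shape},
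$\#Z_{2L}(f_u)\le e^{2\gamma L}G_{\s(u)}(f_u(0))$. So Lemma~\ref{l-basic}(i) gives
\[
\#Z_{n+2L}(f)=\sum_{u\in Z_n(f)}\#Z_{2L}(f_u)\le e^{\gamma(n+2L)}r^\ep
\]
for all $f\in\F_d$. This contradicts Lemma~\ref{l-basic}(ii), and proves
\eqref{e-ind}. \qed

\subsection{Proof of Theorem \ref{t-dim}(i)}
By periodicity and countable stability we may assume that $E\subset[0,1]$. The
map $t\mapsto(t,W(t))$ is $\alpha$-H\"older on $[0,1]$, and $W(E)$ is a projection
of the graph over $E$. So it suffices to show that
$\dim_HE\le\alpha\dim_HW(E)$.

Let $s>\dim_HW(E)$ and $\ep>0$. Cover $W(E)$ by balls of radii $\lambda^{n_i}$,
with $\sum_i\lambda^{sn_i}\le1$ and with all $n_i$ as large as we wish. Since
$\alpha\ge1/2$, Theorem~\ref{t-entropy} gives $\gamma_2=0$. By
Lemma~\ref{l-basic}(iii), the preimage in $[0,1]$ of the $i$-th ball is covered by
at most $b^{\ep n_i}$ intervals of length $b^{-n_i}$. Since
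$\sum_ib^{\ep n_i}b^{-(\alpha s+\ep)n_i}\le1$, we obtain
$\dim_HE\le\alpha s+\ep$. \qed

\section{Proofs of Theorem \ref{t-peano}(i) and Theorem \ref{t-dim}(ii)}\label{S7}

In this section $\alpha<1/2$. By Theorem~\ref{t-entropy},
$e^{\gamma_d}=b\lambda^d>1$ for $d=1,2$, so Corollary~\ref{c-key} applies in both
dimensions. By Lemma~\ref{l-basic}(iii), for every $0<\ep<1$,
\begin{equation}\label{e-frost}
\nu_f(B(y,s))\le C_\ep s^{d-\ep}\qquad(f\in\F_d,\ y\in\R^d,\ s>0).
\end{equation}
We shall also use that, given $R$, every large integer $m$ can be written as
$m=n+2L$ with $L=\lfloor m/(R+2)\rfloor$ and $RL\le n\le2RL$.

We apply Corollary~\ref{c-key} four times. On the frequency side we pass from
points to lines to the plane. On the space side we then pass from the plane to
lines to points. Integrals over an affine subspace of $\R^2$ are taken with
respect to its Lebesgue measure, which for a point is the unit mass.

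\subsection{Decay of the Fourier transform in mean}

\begin{pro}\label{p-freq}
Let $d\in\{0,1,2\}$. There are $C$ and $0<c\le1$ such that, for all $f\in\F$, all
$M\ge1$ and all $d$-dimensional affine subspaces $\Pi\subset\R^2$,
\[
\int_{\Pi\cap\{|\xi|\ge M\}}|\widehat{\nu_f}(\xi)|^2\,d\xi\le CM^{-c}.
\]
\end{pro}

\begin{proof}
For $d=0$ this is Corollary~\ref{c-fourier}. Let $d\ge1$, and assume the statement
for $d-1$ with exponent $c_2$. Take $R,\ep$ from Corollary~\ref{c-key} for $\F_d$
and $c_1=c_2/3$. After a rotation, $\Pi$ is parallel to $\R^d$.

Fix a smooth $\psi\ge0$ which is supported in $\{1/2\le|\xi|\le4\}$ and equals
$1$ on $\{1\le|\xi|\le2\}$. For large $M$, choose $n,L$ as above with
$1\le M\lambda^nr^2<1/\lambda$. Then $r$ is comparable to $M^{-1/(R+2)}$. Set
\[
F(y)=\int_\Pi\psi(\xi/M)\,\overline{\widehat{\nu_f}(\xi)}\,\ee(\xi\cdot y)\,d\xi,
\quad\text{so that}\quad
\int F\,d\nu_f=\int_\Pi\psi(\xi/M)|\widehat{\nu_f}(\xi)|^2d\xi .
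\]
It suffices to bound the last quantity by $Cr^\ep$, since we can then sum over
dyadic values of $M$.

The function $F$ is the convolution of $\nu_f$ with a kernel bounded by
$CM^d(1+M|\pi_dy|)^{-4}$, whose gradient is bounded by $M$ times the same
expression. So \eqref{e-frost}, applied to $\pi_df$, gives
\begin{equation}\label{e-Fbd}
|F|\le r^{-o(1)},\qquad|\nabla F|\le Mr^{-o(1)}.
\end{equation}
With $g_\s$ as in \eqref{e-shape} for the function $f$, define
\[
G_\s(z)=\Big|\int_0^1F\big(\lambda^n(z+g_\s(t))\big)\,dt\Big| .
\]
When $d=1$, a vertical translation multiplies $F$ by a constant of modulus one.
So in both cases $G_\s(z)=G_\s(\pi_dz)$, and we regard $G_\s$ as a function on
$\R^d$. It satisfies (a) by \eqref{e-Fbd}.

To check (b), put $F_1(y)=F(\lambda^nry)$. Splitting $[0,1]$ into intervals of
level $L$, we get
\[
G_\s(z)\le b^{-L}\sum_{w\in\Sigma_L}
\Big|\int_0^1F_1\big(z/r+(g_\s)_w(t)\big)\,dt\Big| .
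\]
So it is enough to show that, for all $g\in\F$ and all unit vectors
$\theta\in\R^d$,
\begin{equation}\label{e-seg}
\int_0^1|\Psi(\tau)|\,d\tau\le r^{c_1},\qquad\text{where }
\Psi(\tau)=\int_0^1F_1(\tau\theta+g(t))\,dt .
\end{equation}

The function $F_1$ is a superposition of exponentials with frequencies in
$\Pi'\cap\{|\xi|\ge1/(2r)\}$, where $\Pi'=\lambda^nr\Pi$, and with total mass at
most $CM^d$. Fix $\vartheta\in C_c^\infty(\R^d)$ equal to $1$ on $B(0,H+1)$, and
write
\[
F_1(y)\,\vartheta\big(\pi_d(y-g(0))\big)=\int_{\Pi'}a(\xi)\,\ee(\xi\cdot y)\,d\xi .
\]
By Plancherel's theorem and \eqref{e-Fbd}, $\|a\|_{L^2(\Pi')}\le r^{-o(1)}$. By the
rapid decay of $\widehat\vartheta$, we have $|a(\xi)|\le r^{10}$ when
$|\xi|\le1/(4r)$ and $L$ is large. Hence for $0\le\tau\le1$,
\[
\Psi(\tau)=\int_{\Pi'\cap\{|\xi|\ge1/(4r)\}}
a(\xi)\,\widehat{\nu_g}(\xi)\,\ee(\tau\,\xi\cdot\theta)\,d\xi+O(r^8).
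\]
We apply Plancherel's theorem in $\tau$, and then the Cauchy--Schwarz inequality
and the induction hypothesis on each of the $(d-1)$-dimensional subspaces
$\Pi'\cap\{\xi\cdot\theta=\text{const}\}$. This bounds the squared $L^2(\R)$ norm
of the last integral by $Cr^{c_2}\|a\|^2_{L^2(\Pi')}$. So \eqref{e-seg} holds for
large $L$.

By \eqref{e-shape} and \eqref{e-Fbd},
\[
\Big|\int F\,d\nu_f\Big|\le b^{-n}\sum_{u\in\Sigma_n}G_{\s(u)}(\pi_df_u(0))+r^7 .
\]
The points $\pi_df_u(0)$ are covered by $C\lambda^{-dn}$ balls $B(y_i,\rho)$. For
each $i$ we apply Corollary~\ref{c-key} to $\pi_df-\lambda^ny_i$ and the functions
$G_\s(\cdot+y_i)$. The right side is then at most
$Cb^{-n}\lambda^{-dn}e^{\gamma_dn}r^\ep+r^7\le Cr^\ep$.
\end{proof}

\subsection{Decay of the oscillation}
Fix a smooth radial probability density $\varphi$ supported in the unit disc. Put
$\varphi_s=s^{-2}\varphi(\cdot/s)$ and $K_s=\varphi_s-\varphi_{\lambda s}$.

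\begin{pro}\label{p-space}
Let $j\in\{2,1,0\}$. There are $C,c>0$ such that, for all $f\in\F$, all $m\ge0$
and all $j$-dimensional affine subspaces $\Pi\subset\R^2$,
\[
\int_\Pi|K_{\lambda^m}*\nu_f|\le C\lambda^{cm}.
\]
\end{pro}

\begin{proof}
We have $|\widehat{K_s}(\xi)|\le C\min\{1,s|\xi|\}$. Splitting the frequencies at
$|\xi|=s^{-1/2}$ and using Proposition~\ref{p-freq} with $d=2$, we get
$\|K_s*\nu_f\|_{L^2}\le Cs^c$ for $s\le1$. The support of $K_s*\nu_f$ has bounded
diameter, so the case $j=2$ follows.

Let $j\le1$, and assume the statement for $j+1$ with exponent $c_2\le1$. Put
$d=2-j$, and take $R,\ep$ from Corollary~\ref{c-key} for $\F_d$ and $c_1=c_2/2$.
After a rotation and a translation, $\Pi=\ker\pi_d$. We may assume that $m$ is
large, and write $m=n+2L$ as above. Splitting $[0,1]$ into intervals of level $n$
gives
\begin{equation}\label{e-split}
K_{\lambda^ns}*\nu_f(y)=b^{-n}\lambda^{-2n}\sum_{u\in\Sigma_n}
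K_s*\nu_{f_u}(\lambda^{-n}y).
\end{equation}
We take $s=r^2$ and integrate over $\Pi$. Only the words $u\in Z_n(\pi_df)$
contribute. Using \eqref{e-shape} and $|\nabla K_{r^2}|\le Cr^{-6}$, we obtain
\begin{equation}\label{e-red}
\int_\Pi|K_{\lambda^m}*\nu_f|\le e^{-\gamma_dn}\sum_{u\in Z_n(\pi_df)}
\big(G_{\s(u)}(\pi_df_u(0))+Cr^4\big),
\end{equation}
where
\[
G_\s(z)=\int_{\Pi-z}|K_{r^2}*\nu_{g_\s}|\qquad(z\in\R^d).
\]

We have $G_\s(z)\le Cr^{-2d}\nu_{\pi_dg_\s}(B(-z,r^2))\le r^{-o(1)}$ by
\eqref{e-frost}. The same argument with $\nabla K_{r^2}$ bounds the Lipschitz
constant of $G_\s$ by $r^{-2-o(1)}$. So (a) holds.

Let $J\subset\R^d$ be a segment of length $r$. By \eqref{e-split}, applied to
$g_\s$ at level $L$ with $s=r$,
\[
\int_JG_\s\le b^{-L}r^{-2}r^{j+1}\sum_{w\in\Sigma_L}
\int_{\Pi-J/r}|K_r*\nu_{(g_\s)_w}| .
\]
The set $\Pi-J/r$ lies in an affine subspace of dimension $j+1$, so each integral
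on the right is at most $Cr^{c_2}$. It vanishes unless $\pi_d(g_\s)_w(0)$ lies in
a fixed ball of radius $C$, which happens for at most
$CN_L^{(d)}\le b^Lr^{d-o(1)}$ words $w$. Since $j+d=2$, we get
$\int_JG_\s\le r^{1+c_2-o(1)}$, and (b) holds.

By Corollary~\ref{c-key}, the right side of \eqref{e-red} is at most $2r^\ep$.
Since $r\le C\lambda^{m/(R+2)}$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{t-peano}(i)}
Let $f\in\F$. By Proposition~\ref{p-space} with $j=0$, the functions
$\varphi_{\lambda^m}*\nu_f$ converge uniformly, at the rate $C\lambda^{cm}$. Their
limit $p_f$ is a density for $\nu_f$, and
\begin{equation}\label{e-bdd}
\sup_{f\in\F}\ \sup_{y\in\C}p_f(y)<\infty .
\end{equation}
The gradient of $\varphi_{\lambda^m}*\nu_f$ is at most $C\lambda^{-3m}$. So
$|p_f(y)-p_f(y')|\le C\lambda^{cm}+C\lambda^{-3m}|y-y'|$ for every $m$, and $p_f$
is H\"older continuous.

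The support of $\nu_f$ is $f([0,1])$, so this set is the closure of the open set
$\{p_f>0\}$. Applying this to $f=W_u$, we see that $W(I_u)$ is the closure of its
interior. The same follows for every compact interval $I$ of positive length,
because $W$ is periodic and the $b$-adic subintervals of $I$ have dense union in
$I$. \qed

\subsection{Proof of Theorem \ref{t-dim}(ii)}
If $y\in W(I_u)$ and $u\in\Sigma_n$, then $W(I_u)\subset B(y,H\lambda^n)$. By
\eqref{e-bdd} there are at most $Cb^n\lambda^{2n}=Cb^{(1-2\alpha)n}$ such words.
This proves that the measure of the level set is finite.

For $u\in\Sigma_n$ put
\[
\mu_y(u)=b^{-n}\lambda^{-2n}p_{W_u}(\lambda^{-n}y).
\]
As a function of $y$, this is the continuous density of the image under $W$ of
Lebesgue measure on $I_u$. So $\mu_y(u)=\sum_{i=0}^{b-1}\mu_y(ui)$ for every $y$.
Hence $\mu_y$ defines a measure of total mass $p_W(y)$ on the space of digit
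sequences, which we push forward to $[0,1]$. It is carried by $W^{-1}(y)$, because
$\mu_y(u)=0$ unless $y\in W(I_u)$. By \eqref{e-bdd}, it gives mass at most
$Cb^{-(1-2\alpha)n}$ to any interval of length $b^{-n}$. When $p_W(y)>0$, the mass
distribution principle shows that the level set has positive
$(1-2\alpha)$-dimensional measure. \qed

\section{Proof of Theorem \ref{t-peano}(ii)}\label{S8}

The curve is covered by $b^n$ discs of radius $H\lambda^n$, which settles the case
$\alpha>1/2$. Let $\alpha=1/2$, so that $\lambda^2=1/b$, and let $\Leb$ denote
area. The function $f\mapsto\Leb(f([0,1]))$ is upper semicontinuous under uniform
convergence, so it attains its maximum $a$ on $\F$. We assume that $a>0$ and derive
a contradiction. Step 2 adapts the density point argument familiar from
self-affine tiles \cite{LaWa96}.

\medskip\noindent{\em Step 1. The pieces of a maximizer do not overlap.}

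Let $\M=\{f\in\F:\Leb(f([0,1]))=a\}$, a set closed under uniform limits. For
$f\in\M$,
\[
a\le\sum_{u\in\Sigma_n}\Leb(f(I_u))=b^{-n}\sum_{u\in\Sigma_n}\Leb(f_u([0,1]))\le a .
\]
So every $f_u$ is in $\M$, and the sets $f(I_u)$, $u\in\Sigma_n$, have area
$ab^{-n}$ and are disjoint up to null sets. Their diameters tend to zero, so
\begin{equation}\label{e-tile}
\nu_f=a^{-1}\Leb|_{f([0,1])}\qquad(f\in\M).
\end{equation}

Fix $f\in\M$, with coefficients $z_j$. Choose $n_1<n_2<\cdots$ with
$n_{l+1}-n_l\to\infty$ such that $z_{n_l+j}$ converges, say to $z_j^*$, for every
$j\in\Z$. Then $\Lambda^{-1}\le|z_j^*|\le\Lambda$ for all $j$. For $x$ in the
compact group $\Z_b=\varprojlim\Z/b^n\Z$, the numbers $\ee(b^jx)$ are well
defined, and we put
\[
g^x(t)=\sum_{j\in\Z}\lambda^jz_j^*\,\ee(b^jx)\big(\ee(b^jt)-1\big).
\]
This function depends continuously on $x$. Suppose that $u_l\in\Sigma_{n_l}$ and
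that $\bar u_l\to x$ along a subsequence. Then by \eqref{e-piece},
$f_{u_l}-f_{u_l}(0)\to g^x$ uniformly on $[0,1]$ along that subsequence. In
particular, every $g^x$ is in $\M$.

\medskip\noindent{\em Step 2. Each $g^x$ is part of a tiling.}

Let $D_0$ be the open disc of radius $2H$ about $0$. We claim that for every
$x\in\Z_b$ there are finitely many functions $\phi_i$, each a translate of some
$g^{x'}$, such that
\begin{equation}\label{e-complete}
\nu_{g^x}+\sum_i\nu_{\phi_i}=a^{-1}\Leb\qquad\text{on }D_0 .
\end{equation}

By \eqref{e-tile}, $f(t)$ is a density point of $f([0,1])$ for almost every $t$. By
the Borel--Cantelli lemma, for almost every $t$ the integers
$\lfloor b^{n_l}t\rfloor$ have every point of $\Z_b$ as a limit point. Fix $t$ with
both properties, and let $u_l$ be the word formed by its first $n_l$ digits. Pass
to a subsequence with $\bar u_l\to x$. By Step 1, the measure
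\[
\sum_{u\in\Sigma_{n_l}}\nu_{f_u-f_{u_l}(0)}
\]
is the restriction of $a^{-1}\Leb$ to $\lambda^{-n_l}f([0,1])-f_{u_l}(0)$. By the
choice of $t$, it converges to $a^{-1}\Leb$ on bounded sets. A term whose support
meets $D_0$ has all of its unit mass in $B(0,3H)$, so there are at most
$9\pi H^2/a$ such terms. Along a further subsequence their number is constant and
each of them converges. This gives \eqref{e-complete}.

\medskip\noindent{\em Step 3. A disc which stays covered.}

By \eqref{e-complete}, $D_0$ is covered by finitely many translates of compact sets
$g^x([0,1])$. So there is $x$ such that $g^x([0,1])$ contains an open disc $D$, say
with centre $y_0$ and radius $2s$. Note that $D\subset D_0$ and $s\le H$. Let $D'$
be the concentric open disc of radius $s$.

As $x'\to x$ we have $\liminf\nu_{g^{x'}}(D)\ge a^{-1}\Leb(D)$. On the other hand,
if $\phi\in\F$ and $\phi([0,1])$ meets $D'$, then $\nu_\phi(D)\ge(s/H)^2$ by
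\eqref{e-hol}. So for $x'$ close to $x$, none of the functions $\phi_i$ which
\eqref{e-complete} provides for $x'$ has an image meeting $D'$. Therefore
\begin{equation}\label{e-stable}
\nu_{g^{x'}}=\nu_{g^x}=a^{-1}\Leb\quad\text{on }D',\qquad
\text{for all $x'$ close to $x$.}
\end{equation}

\medskip\noindent{\em Step 4. Differentiation of \eqref{e-stable}.}

For $k\ge1$, $q\in\Z_b$ and $t\in[0,1]$ we have
\[
g^{x+b^kq}(t)-g^x(t)=(\lambda b)^{-k}\big(v_k(q)\,t+O(b^{-k})\big),
\]
where
\[
v_k(q)=2\pi\ii\sum_{j\ge1}(\lambda b)^{-j}z^*_{-k-j}\,\ee(b^{-k-j}x)
\big(\ee(b^{-j}q)-1\big).
\]
The functions $v_k$ are uniformly bounded. The Fourier coefficient of $v_k$ at the
character $q\mapsto\ee(q/b)$ of $\Z_b$ has modulus at least
$2\pi/(\lambda b\Lambda)$. So we can choose $q_k$ such that $v_k(q_k)$ converges,
along a subsequence, to some $v\ne0$.

Let $\psi\in C_c^\infty(D')$. By \eqref{e-stable},
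$\int_0^1\psi(g^{x+b^kq_k}(t))\,dt=\int_0^1\psi(g^x(t))\,dt$ for large $k$.
Multiplying the difference by $(\lambda b)^k$ and passing to the limit, we get
\[
\int_0^1t\,(\partial_v\psi)(g^x(t))\,dt=0 .
\]
Write the image under $g^x$ of the measure $t\,dt$ on $[0,1]$ as
$a^{-1}\tau\,d\Leb$. We have shown that $\partial_v\tau=0$ on $D'$ in the sense of
distributions. Hence $\tau(y+v')=\tau(y)$ for almost every $y\in B(y_0,s/4)$, where
$v'=2sv/(3|v|)$.

By Step 1, for every word $w$ we have $\tau\in I_w$ almost everywhere on
$g^x(I_w)$. Choose $u$ with $g^x(I_u)\subset B(y_0,s/4)$, and let $S$ be the set of
$y\in D'$ for which $\tau(y)$ is an interior point of $I_u$. Then $S$ has positive
area, and up to a null set it lies in $g^x(I_u)$. But almost every point of $S+v'$
also belongs to $S$, although $B(y_0+v',s/4)$ is disjoint from $B(y_0,s/4)$. This
contradiction shows that $a=0$. \qed

\section{A final remark about non-integer bases}\label{S9}

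The series \eqref{e-W} makes sense for every real $b>1$, although it is then no
longer the boundary function of a power series. The conjecture in \cite{LLZ26} is
stated in that generality, and it includes the exponent $\alpha=1$. Our proofs do
not cover these cases. We used $\alpha<1$ to make the family $\F$ compact up to
translation. We used the integrality of $b$ in \eqref{e-piece}, where it makes the
difference of two pieces smooth. For other bases this difference is in general
again a rough lacunary series, and Step 3 in the proof of Proposition~\ref{p-key}
would need a substitute.

\end{document}
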